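\documentclass[letterpaper,12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{hooley}{Hooley's Theorem}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calP}{\mathcal{P}}
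\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclarePairedDelimiter{\set}{\lbrace}{\rbrace}
\DeclarePairedDelimiter{\parens}{\lparen}{\rparen}

\title[Approximation by roots of polynomial congruences]{Metric approximation by roots of polynomial congruences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  Let $f$ be an irreducible integer polynomial of degree at least two.
  Hooley (1964) showed that the fractions $\nu/n$ with
  $f(\nu)\equiv 0 \pmod n$ are equidistributed. We determine the
  exponent to which they approximate a typical real number: for every
  $\varepsilon>0$, almost every $x\in[0,1]$ satisfies
  $\abs{x-\nu/n}<n^{-1+\varepsilon}$ infinitely often, and the exponent
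  $1$ is best possible. In fact, almost all intervals of length
  $N^{-1}\exp((\log N)^{1/2+o(1)})$ contain such a fraction with
  $n\leq N$. Results at this scale were previously available only in
  degree two. We deduce, in every degree, a version of Khintchine's
  Theorem with extra divergence and an analogue of the
  Jarn\'ik--Besicovitch Theorem.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and results}
\label{sec:intro}

Fix a polynomial $f$ of degree $d\geq 2$ that is irreducible in
$\ZZ[X]$. By a \emph{root} we mean a pair of integers $(\nu,n)$ with
$0\leq \nu<n$ and $f(\nu)\equiv 0\pmod n$. Given
$\Psi:\NN\to\RR_{\geq 0}$, we study the set
\begin{equation*}
  W_f(\Psi) := \set*{x\in[0,1] : \abs*{x-\frac{\nu}{n}}<\Psi(n)
    \textrm{ for infinitely many roots } (\nu,n)}.
\end{equation*}
When $\Psi(n)=n^{-\tau}$ we write $W_f(\tau)$.

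If all numerators are allowed and $\Psi$ is non-increasing, then
Khintchine's Theorem~\cite{Khintchine} gives the Lebesgue measure of
the corresponding set. Here there are far fewer fractions. The number
$R(n)$ of roots with modulus $n$ is bounded on average:
\begin{equation}\label{eq:count}
  \sum_{n\leq N} R(n) \ll N
\end{equation}
(see~\cite{Hooley64}). Write $\lambda$ for Lebesgue measure. For
non-increasing $\Psi$, partial summation and the Borel--Cantelli Lemma
give
\begin{equation}\label{eq:convergence}
  \sum_{n=1}^\infty \Psi(n)<\infty \quad\implies\quad \lambda(W_f(\Psi))=0 .
\end{equation}
In particular, $W_f(\tau)$ is null for $\tau>1$. If the fractions
$\nu/n$ were independent uniform random points, then $W_f(\tau)$ would
have full measure for every $\tau<1$. The problem is to prove this for
the actual roots. The basic result on their distribution is the
following.

\begin{hooley}[\cite{Hooley64}, 1964]
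  As $N\to\infty$, the fractions $\nu/n$, where $(\nu,n)$ runs over the
  roots with $n\leq N$, become equidistributed in $[0,1]$.
\end{hooley}

Hooley's proof saves a power of $\log N$, as does its generalization by
Kowalski and Soundararajan~\cite{KS}. Our problem concerns intervals of
length close to $1/N$, about which such savings say nothing.

In degree two there are much finer tools, because the roots are
parametrized by binary quadratic forms. Fouvry and Iwaniec~\cite{FI}
showed that the roots of $X^2+1$ are well spaced at the scale $1/N$.
Marklof and Welsh~\cite{MW} obtained limit laws at that scale for
polynomials $X^2-D$, using the horocycle flow. The metric approximation
problem for $X^2+1$, with the moduli restricted to primes, was raised
by Hauke and Kowalski~\cite{HK}.

For $d\geq 3$ much less is known. Parametrizations of the roots were
developed by Hooley~\cite{Hooley78} and Heath-Brown~\cite{HB} for pure
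cubics, and by Welsh~\cite{Welsh} in general. Welsh deduces a spacing
property for the points $(\nu^{d-1}/n,\dots,\nu/n)$ in the
$(d-1)$-dimensional torus. That property does not prevent the single
coordinate $\nu/n$ from clustering, and we know of no polynomial of
degree at least three for which the almost sure exponent of
approximation has been determined. We determine it for all of them.

\begin{theorem}\label{thm:exponent}
  Let $0<\tau<1$. For almost every $x\in[0,1]$,
  \begin{equation*}
    \#\set*{\textrm{roots } (\nu,n) : n\leq N,\ \abs*{x-\frac{\nu}{n}}<n^{-\tau}}
    = N^{1-\tau+o(1)} \qquad (N\to\infty).
  \end{equation*}
  Together with~\eqref{eq:convergence}, this gives
  \begin{equation*}
    \lambda(W_f(\tau)) =
    \begin{cases}
      1 &\textrm{if } \tau<1,\\
      0 &\textrm{if } \tau>1.
    \end{cases}
  \end{equation*}
\end{theorem}

\begin{remark}
  Let $F(X,Y)=Y^df(X/Y)$. There is an explicit family of roots, given
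  by $n=\abs{F(a,b)}$ and $b\nu\equiv a\pmod n$ whenever $b$ is coprime
  to $n$. For $d\geq3$ it has only $O(N^{2/d})$ members with $n\leq N$,
  by a theorem of Mahler~\cite{Mahler}, so it cannot give any exponent
  beyond $2/d$.
\end{remark}

Theorem~\ref{thm:exponent} comes from a statement about roots in almost
all short intervals, which is our main result. Put
\begin{equation*}
  \calE(N) := \exp\parens*{50\sqrt{\log N}\,\log\log N} \qquad (N\geq 3),
\end{equation*}
an increasing function with $\calE(N)=N^{o(1)}$. An integer is called
\emph{$L$-smooth} if none of its prime factors exceeds $L$.

\begin{theorem}\label{thm:main}
  Let $N$ be sufficiently large in terms of $f$, and let
  \begin{equation*}
    \calE(N)\leq L\leq N \qquad\textrm{and}\qquad \frac{L}{N}\leq \Delta\leq 1 .
  \end{equation*}
  Then for all $x\in\RR/\ZZ$ outside a set of measure at most
  \begin{equation*}
    \exp\parens*{-\frac{\log L}{100\log\log N}},
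  \end{equation*}
  there are at least $\Delta N/L$ roots $(\nu,n)$ such that $\nu/n$
  lies in the arc $[x,x+\Delta)$ and $n$ is a squarefree $L$-smooth
  integer in $(N/L,N]$.
\end{theorem}

\begin{remark}
  The constants $50$ and $100$ do not depend on $f$ or on its degree.
  We have not tried to optimize them.
\end{remark}

Since the exceptional sets are small, good approximations exist at
every large height, as in Dirichlet's Theorem.

\begin{corollary}\label{cor:dirichlet}
  For almost every $x\in[0,1]$ and all $N\geq N_0(x,f)$, there is a
  root $(\nu,n)$ with
  \begin{equation*}
    n\leq N \qquad\textrm{and}\qquad \abs*{x-\frac{\nu}{n}}<\frac{2\,\calE(N)}{N}.
  \end{equation*}
\end{corollary}

For general approximating functions we obtain a partial converse
to~\eqref{eq:convergence}.

\begin{corollary}\label{cor:khintchine}
  If $\Psi:\NN\to\RR_{\geq0}$ is non-increasing, then
  \begin{equation*}
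    \lambda(W_f(\Psi)) =
    \begin{cases}
      1 &\textrm{if } \sum_{n\geq 3} \Psi(n)/\calE(n)=\infty,\\
      0 &\textrm{if } \sum_{n\geq 3} \Psi(n)<\infty.
    \end{cases}
  \end{equation*}
\end{corollary}

The factor $\calE(n)$ is too small to affect Hausdorff dimension, so
the analogue of the Jarn\'ik--Besicovitch Theorem holds in full.

\begin{corollary}\label{cor:jarnik}
  For every $\tau\geq 1$, the set $W_f(\tau)$ has Hausdorff dimension
  $1/\tau$.
\end{corollary}

We do not determine the measure of $W_f(\tau)$ at the critical value
$\tau=1$. More generally, we leave the following open.

\begin{question}\label{q:khintchine}
  Let $d\geq3$. Does $W_f(\Psi)$ have full measure for every
  non-increasing $\Psi$ with $\sum_n\Psi(n)=\infty$?
\end{question}

An answer will have to involve moduli with larger prime factors than
ours. Indeed, Theorem~\ref{thm:main} becomes false if the power
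$(\log N)^{1/2}$ in the definition of $\calE(N)$ is replaced by any
smaller power.

\begin{proposition}\label{prop:sharp}
  Let $2\leq L\leq\exp(\frac12\sqrt{\log N})$. The set of
  $x\in\RR/\ZZ$ for which $[x,x+L/N)$ contains $\nu/n$ for some root
  with $n\leq N$ squarefree and $L$-smooth has measure
  $O(\exp(-\sqrt{\log N}))$.
\end{proposition}

The proof of Theorem~\ref{thm:main} uses no parametrization of the
roots. We choose a root at random, with modulus $n=m\ell$, where $\ell$
is a product of primes of size about $L^{1/5}$ and $m$ is a much
smaller product of primes of size about $(\log N)^3$.

In~\S\ref{sec:collisions} we show that two independent fractions with
denominators of the type $\ell$ are not much more likely to be close
than two uniform random points. By the Cauchy--Schwarz inequality we
may assume that the denominators share a prime $p$. Multiplying by $p$
removes it and leaves a close pair with smaller denominators. That
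smaller pair determines a non-zero value of $F$ which $p$ must divide,
so it arises from very few primes $p$. Repeating this step reaches
almost the scale $1/N$. Extracting a common prime from smooth numbers
is familiar from Vaughan's work on Waring's problem~\cite{Vaughan}.
The collision count is in the spirit of the leftover hash
lemma~\cite{ILL}, with a random prime used as in Karp--Rabin
fingerprinting~\cite{KR}.

This bound loses an unbounded factor, so on its own it does not even
give a set of positive measure. In~\S\ref{sec:variance} we cancel the
loss by averaging over the many roots modulo $m$. The separation of $m$
from $\ell$ through the Chinese Remainder Theorem and residue classes
modulo $m$ is due to Hooley~\cite{Hooley64} (see also~\cite{KS}). We
apply it in mean square over the frequencies, which lets us keep the
cancellation in the sum over $\ell$.

\section{Notation}
\label{sec:notation}

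We write $\TT=\RR/\ZZ$ and $e(x)=e^{2\pi i x}$, and $\norm{x}$ is the
distance from $x$ to the nearest integer. The open interval with center
$x$ and radius $r$ is $B(x,r)$. Both $A\ll B$ and $A=O(B)$ mean that
$\abs{A}\leq CB$ for a constant $C$, which may depend on $f$ and,
in~\S\ref{sec:exponent}, on $\tau$. We use $\PP$ and $\EE$ for
probability and expectation, and a subscript on $\EE$ names the
variable being averaged.

\section{Proof of Theorem~\ref{thm:exponent}}
\label{sec:exponent}

Here we assume Theorem~\ref{thm:main} and derive
Theorem~\ref{thm:exponent} and Corollary~\ref{cor:dirichlet}. In this
section and the next, $N_t=2^t$.

\begin{lemma}\label{lem:eventually}
  Suppose that $\Delta_t\to0$ and that $\Delta_t\geq\calE(N_t)/N_t$ for
  all large $t$. Then for almost every $x\in[0,1]$ and all
  $t\geq t_0(x)$, there are at least $\Delta_tN_t/\calE(N_t)$ roots
  with $n\leq N_t$ and $\abs{x-\nu/n}<\Delta_t$.
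\end{lemma}

\begin{proof}
  Apply Theorem~\ref{thm:main} with $N=N_t$, $L=\calE(N_t)$ and
  $\Delta=\Delta_t$. The exceptional set has measure at most
  $\exp(-\frac12\sqrt{t\log 2})$, which is summable over $t$. By the
  Borel--Cantelli Lemma, almost every $x$ is exceptional for only
  finitely many $t$. If $x<1$ and $t$ is large, then $x+\Delta_t<1$,
  so every fraction in the arc $[x,x+\Delta_t)$ satisfies
  $\abs{x-\nu/n}<\Delta_t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exponent}]
  Let $Z(x,N)$ be the counting function in the statement.
  Lemma~\ref{lem:eventually} with $\Delta_t=N_t^{-\tau}$ shows that
  $Z(x,N_t)\geq N_t^{1-\tau}/\calE(N_t)$ for almost every $x$ and all
  large $t$. In the other direction,~\eqref{eq:count} gives
  \begin{equation*}
    \int_0^1 Z(x,N_t)\,dx \leq 2\sum_{n\leq N_t}R(n)n^{-\tau}\ll N_t^{1-\tau}.
  \end{equation*}
  By Markov's inequality and the Borel--Cantelli Lemma,
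  $Z(x,N_t)\leq t^2N_t^{1-\tau}$ for almost every $x$ and all large
  $t$. As $Z(x,N)$ is non-decreasing in $N$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dirichlet}]
  Take $\Delta_t=\calE(N_t)/N_t$ in Lemma~\ref{lem:eventually}. If
  $N_t\leq N<N_{t+1}$, then $\Delta_t\leq 2\,\calE(N)/N$.
\end{proof}

\section{Ubiquity and mass transference}
\label{sec:ubiquity}

Corollaries~\ref{cor:khintchine} and~\ref{cor:jarnik} follow from
Theorem~\ref{thm:main} and two general results on $\limsup$ sets. We
state these in the form we need.

\begin{definition*}[Local ubiquity]
  Let $\rho_t\to0$ be positive numbers, and let $l_t<N_t$ increase to
  infinity, both defined for large $t$. The roots are \emph{locally
  ubiquitous relative to} $(\rho_t,l_t,N_t)$ if there is a $\kappa>0$
  such that, for each interval $I\subset[0,1]$ and all $t\geq t_0(I)$,
  \begin{equation*}
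    \lambda\parens[\Bigg]{I\cap\bigcup_{\substack{(\nu,n)\textrm{ a root}\\ l_t<n\leq N_t}}
      B\parens*{\frac{\nu}{n},\rho_t}}\geq\kappa\lambda(I).
  \end{equation*}
\end{definition*}

The first result is contained in~\cite[Theorem~1, Corollary~2]{BDV}.

\begin{theorem}[Beresnevich--Dickinson--Velani]\label{thm:bdv}
  Suppose that the roots are locally ubiquitous relative to
  $(\rho_t,l_t,N_t)$ and that $\limsup_t\rho_{t+1}/\rho_t<1$. If $\Psi$
  is positive, non-increasing and tends to zero, and if
  $\sum_t\Psi(N_t)/\rho_t=\infty$, then $\lambda(W_f(\Psi))=1$.
\end{theorem}

\begin{proof}[Proof of Corollary~\ref{cor:khintchine}]
  The convergence case is~\eqref{eq:convergence}. In the divergence
  case $\Psi$ is positive. We may assume that it tends to zero, since
  otherwise $W_f(\Psi)\supset W_f(1/2)$.

  Put $\rho_t=\calE(N_t)/N_t$ and $l_t=N_t/\calE(N_t)$, so that
  $\rho_{t+1}/\rho_t\to1/2$. By Theorem~\ref{thm:main}, the union in
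  the definition above covers all of $[0,1]$ except for a set whose
  measure tends to zero. Hence the roots are locally ubiquitous, with
  $\kappa=1/2$. Finally, for $t\geq2$,
  \begin{equation*}
    \sum_{N_t<n\leq N_{t+1}}\frac{\Psi(n)}{\calE(n)}
    \leq \frac{N_t\Psi(N_t)}{\calE(N_t)}=\frac{\Psi(N_t)}{\rho_t},
  \end{equation*}
  so Theorem~\ref{thm:bdv} applies.
\end{proof}

The second result is the Mass Transference Principle~\cite{BV} for the
unit interval.

\begin{theorem}[Beresnevich--Velani]\label{thm:mtp}
  Let $x_i\in[0,1]$, let $r_i\to0$ be positive, and let $0<s<1$. If
  $\limsup_i B(x_i,r_i^s)$ contains almost every point of $[0,1]$, then
  $[0,1]\cap\limsup_i B(x_i,r_i)$ has infinite $s$-dimensional
  Hausdorff measure.
\end{theorem}

\begin{proof}[Proof of Corollary~\ref{cor:jarnik}]
  If $s>1/\tau$, then $\sum_nR(n)n^{-\tau s}$ converges
  by~\eqref{eq:count}, and the natural covers of $W_f(\tau)$ show that
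  its dimension is at most $s$. If $0<s<1/\tau$, then $W_f(\tau s)$ has
  full measure by Theorem~\ref{thm:exponent}, and
  Theorem~\ref{thm:mtp} shows that the dimension is at least $s$.
\end{proof}

\section{A random root}
\label{sec:random}

We now construct the probability measure on roots that is used to prove
Theorem~\ref{thm:main}. From here through~\S\ref{sec:main}, the numbers
$N$ and $L$ are as in that theorem, and every inequality is asserted
for $N$ sufficiently large in terms of $f$ alone.

Put
\begin{equation*}
  P=L^{1/5},\qquad Q=(\log N)^3,\qquad y=\frac{\log P}{\log\log N},
  \qquad v=\lfloor y/4\rfloor,
\end{equation*}
and define the integer $w$ by
\begin{equation}\label{eq:w}
  (2P)^{w+3}\leq N<(2P)^{w+4}.
\end{equation}
The hypotheses on $L$ give $w\geq1$, $2Q<P$ and
$10\sqrt{\log N}\leq y\leq\log N$. Since $w+3\leq\log N/\log P$, we
have
\begin{equation}\label{eq:loss}
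  (\log N)^{w+3}\leq\exp\parens*{\frac{\log N}{y}}\leq e^{y/100}\leq P^{1/100}.
\end{equation}

Let $\calS$ be the set of primes modulo which $f$ has at least two
distinct zeros. For each $p\in\calS$ fix two of them, $r_p$ and $r_p'$.
All but finitely many of the primes that split completely in the
splitting field of $f$ belong to $\calS$. The Chebotarev Density
Theorem therefore gives
\begin{equation}\label{eq:chebotarev}
  \#(\calS\cap(Y,2Y])\gg\frac{Y}{\log Y}
\end{equation}
for all large $Y$. Set $M=\lceil P/(\log N)^2\rceil$. Then
\begin{equation*}
  (w+2)M\leq\frac{2P}{\log P\,\log N}
  \qquad\textrm{and}\qquad
  v\lceil3\log N\rceil\leq(\log N)^2=\frac{Q}{\log N}.
\end{equation*}
So by~\eqref{eq:chebotarev} we can choose pairwise disjoint sets
\begin{align*}
  \calP_1,\dots,\calP_{w+2}&\subset\calS\cap(P,2P], & \#\calP_j&=M,\\
  \calQ_1,\dots,\calQ_v&\subset\calS\cap(Q,2Q], & \#\calQ_i&=\lceil3\log N\rceil.
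\end{align*}
For $1\leq j\leq w+2$ define
\begin{equation*}
  \calL_j=\set{p_1\cdots p_j : p_i\in\calP_i},
  \qquad\textrm{and let}\qquad
  \calM=\set{q_1\cdots q_v : q_i\in\calQ_i}.
\end{equation*}
Note that $\#\calL_j=M^j$, and that every $m\in\calM$ satisfies
\begin{equation}\label{eq:m}
  m\leq(2Q)^v\leq(\log N)^{4v}\leq P.
\end{equation}

\begin{definition*}[The random root]
  Choose $\ell\in\calL_{w+2}$ and $m\in\calM$ uniformly and
  independently. Given these, choose $a$ uniformly among the $2^v$
  classes modulo $m$ that are congruent to $r_q$ or $r_q'$ modulo each
  prime $q\mid m$. Let $n=m\ell$, and define $0\leq\nu<n$ by
  \begin{equation*}
    \nu\equiv a \pmod m,\qquad \nu\equiv r_p\pmod p\quad\textrm{for every prime } p\mid\ell.
  \end{equation*}
\end{definition*}

\begin{lemma}\label{lem:support}
  The pair $(\nu,n)$ is always a root, and $n$ is a squarefree
  $L$-smooth integer in $(N/L,N]$. No pair occurs with probability
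  greater than $P^4/N$.
\end{lemma}

\begin{proof}
  The modulus $n$ is a product of distinct primes not exceeding
  $2P\leq L$, and $f(\nu)$ is divisible by each of them.
  By~\eqref{eq:w} and~\eqref{eq:m} we have $n\leq P(2P)^{w+2}\leq N$.
  By~\eqref{eq:w} and~\eqref{eq:loss},
  \begin{equation*}
    n\geq P^{w+2}>\frac{N}{2^{w+4}P^2}\geq\frac{N}{P^3}>\frac NL.
  \end{equation*}
  As $n$ determines $\ell$, each pair has probability at most
  \begin{equation*}
    M^{-(w+2)}\leq(\log N)^{2(w+2)}P^{-(w+2)}\leq P^4/N.\qedhere
  \end{equation*}
\end{proof}

For $m\in\calM$ and $\ell\in\calL_j$, define $\xi_m(\ell)=s/\ell\in\TT$,
where the class of $s$ modulo $\ell$ is determined by
\begin{equation}\label{eq:s}
  ms\equiv r_p\pmod p\qquad\textrm{for every prime } p\mid\ell.
\end{equation}
We need two identities for these points. First, if $j\leq w+1$, then
\begin{equation}\label{eq:parent}
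  p\,\xi_m(p\ell)=\xi_m(\ell)\qquad(\ell\in\calL_j,\ p\in\calP_{j+1}),
\end{equation}
because a solution of~\eqref{eq:s} for $p\ell$ is also a solution for
$\ell$. Second, write $\bar\ell$ for an inverse of $\ell$ modulo $m$.
The random root satisfies $\nu\equiv a\ell\bar\ell+ms\pmod{m\ell}$, and
therefore
\begin{equation}\label{eq:crt}
  \frac{\nu}{n}=\frac{a\bar\ell}{m}+\xi_m(\ell)\qquad\textrm{in }\TT.
\end{equation}

\section{Close pairs of roots}
\label{sec:collisions}

Throughout this section $m\in\calM$ is fixed, and we write $\xi$ for
$\xi_m$. Our goal is an upper bound for the probability that two of the
points $\xi(\ell)$ are close together. We start with the effect of a
single prime.

\begin{lemma}\label{lem:fewprimes}
  Let $1\leq j\leq w+1$, let $\ell,\ell'\in\calL_j$ be distinct, and
  let $0<\eta\leq1/(8P)$. Then at most $\log N$ primes
  $p\in\calP_{j+1}$ satisfy
  \begin{equation}\label{eq:close}
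    \norm{\xi(p\ell)-\xi(p\ell')}\leq\eta,
  \end{equation}
  and there are none unless $\norm{\xi(\ell)-\xi(\ell')}\leq2P\eta$.
\end{lemma}

\begin{proof}
  Suppose that $p$ satisfies~\eqref{eq:close}. Choose integers $s,s'$
  such that $s/(p\ell)$ and $s'/(p\ell')$ represent $\xi(p\ell)$ and
  $\xi(p\ell')$ and differ by at most $\eta$. Put $k=s\ell'-s'\ell$.
  Then
  \begin{equation*}
    \frac{k}{\ell\ell'}=p\parens*{\frac{s}{p\ell}-\frac{s'}{p\ell'}}
  \end{equation*}
  has absolute value at most $2P\eta\leq1/4$, and by~\eqref{eq:parent}
  it represents $\xi(\ell)-\xi(\ell')$. This proves the second
  assertion. A point of $\TT$ has at most one representative in
  $[-1/4,1/4]$, so it also shows that \emph{the integer $k$ does not
  depend on $p$}.

  By~\eqref{eq:s} we have $ms\equiv ms'\equiv r_p\pmod p$. With
  $b=\ell'-\ell$, this gives $mk\equiv r_pb\pmod p$. Recalling that
  $F(X,Y)=Y^df(X/Y)$, we get
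  \begin{equation*}
    F(mk,b)\equiv b^df(r_p)\equiv0\pmod p.
  \end{equation*}
  Thus every prime satisfying~\eqref{eq:close} divides the one integer
  $F(mk,b)$. This integer is non-zero, because $b\neq0$ and $f$ has no
  rational zero. Moreover $\abs{mk}\leq m\ell\ell'\leq N^2$ and
  $\abs b\leq N$, so $F(mk,b)\ll N^{2d}$. The number of its prime
  factors exceeding $P$ is therefore at most
  $(2d+1)\log N/\log P\leq\log N$.
\end{proof}

To apply the lemma we must arrange that two denominators have a prime
in common. For this we use the kernel
\begin{equation*}
  K_\eta(x)=\max\set*{0,\,1-\frac{\norm x}{\eta}}\qquad(0<\eta\leq1/2),
\end{equation*}
which is positive definite because
\begin{equation}\label{eq:kernel}
  K_\eta(\alpha-\beta)=\frac1\eta\,\lambda\parens[\big]{[\alpha,\alpha+\eta)\cap[\beta,\beta+\eta)}
  \qquad(\alpha,\beta\in\TT).
\end{equation}
For $0\leq i\leq w$ put
\begin{equation*}
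  \delta_i=\frac14(4P)^{-i}
  \qquad\textrm{and}\qquad
  C_i=\PP\parens[\Big]{u\equiv u' \ (\mathrm{mod}\ m)\ \textrm{ and }\ \norm{\xi(u)-\xi(u')}\leq\delta_i},
\end{equation*}
where $u$ and $u'$ are independent uniform elements of $\calL_{i+2}$.

\begin{proposition}[Close pairs]\label{prop:collisions}
  For $0\leq i\leq w$ we have
  \begin{equation*}
    C_i\leq(\log N)^{4(i+1)}\,\frac{\delta_i}{m}.
  \end{equation*}
\end{proposition}

\begin{proof}
  We use induction on $i$. For $i=0$, write $u=p_1p_2$. Once $u'$ and
  $p_1$ are given, the congruence $u\equiv u'\pmod m$ confines $p_2$ to
  a single class modulo $m$. By~\eqref{eq:m}, that class contains at
  most $P/m+1\leq2P/m$ integers of $(P,2P]$. Hence
  \begin{equation*}
    C_0\leq\frac{2P}{mM}\leq\frac{2(\log N)^2}{m}\leq(\log N)^4\,\frac{\delta_0}{m}.
  \end{equation*}

  Now let $1\leq i\leq w$, and put $\eta=2\delta_i$. Then
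  $\eta\leq1/(8P)$ and $2P\eta=\delta_{i-1}$. Give
  $(\ZZ/m\ZZ)\times\TT$ the product of counting measure and Lebesgue
  measure. For $u\in\calL_{i+2}$, let $\Phi(u)$ be $\eta^{-1/2}$ times
  the indicator function of
  \begin{equation*}
    \set{u\bmod m}\times[\xi(u),\xi(u)+\eta).
  \end{equation*}
  By~\eqref{eq:kernel}, these functions have inner products
  \begin{equation*}
    \langle\Phi(u),\Phi(u')\rangle
    =\one_{u\equiv u'\,(\mathrm{mod}\,m)}\,K_\eta(\xi(u)-\xi(u')).
  \end{equation*}
  Since $K_\eta(x)\geq1/2$ when $\norm x\leq\delta_i$, we have
  $C_i\leq2\norm{\EE_u\Phi(u)}_2^2$.

  Write $u=p\ell$, where $p\in\calP_{i+2}$ and $\ell\in\calL_{i+1}$ are
  uniform and independent. By the Cauchy--Schwarz inequality in $p$,
  \begin{equation}\label{eq:sameprime}
    C_i\leq2\,\EE_p\norm{\EE_\ell\Phi(p\ell)}_2^2
    =2\,\EE_{\ell,\ell'}\EE_p\langle\Phi(p\ell),\Phi(p\ell')\rangle,
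  \end{equation}
  where $\ell'$ is an independent copy of $\ell$. The inner product
  in~\eqref{eq:sameprime} lies in $[0,1]$. As $p$ is coprime to $m$, it
  vanishes unless $\ell\equiv\ell'\pmod m$ and~\eqref{eq:close} holds.

  The event $\ell=\ell'$ has probability $M^{-(i+1)}$. If
  $\ell\neq\ell'$, then Lemma~\ref{lem:fewprimes} shows that the
  average over $p$ is at most $(\log N)/M$, and that it vanishes unless
  $(\ell,\ell')$ belongs to the event defining $C_{i-1}$. Therefore
  \begin{equation}\label{eq:recursion}
    C_i\leq\frac{2}{M^{i+1}}+\frac{2\log N}{M}\,C_{i-1}.
  \end{equation}
  Using $M\geq P/(\log N)^2$ and $m\leq P$, we bound the first term by
  \begin{equation*}
    \frac{2(\log N)^{2(i+1)}}{mP^{i}}
    =2\parens*{4(\log N)^2}^{i+1}\frac{\delta_i}{m}
    \leq\frac12(\log N)^{4(i+1)}\frac{\delta_i}{m}.
  \end{equation*}
  By the induction hypothesis, the second term is at most
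  \begin{equation*}
    \frac{2(\log N)^3}{P}\,(\log N)^{4i}\,\frac{4P\delta_i}{m}
    =8(\log N)^{4i+3}\frac{\delta_i}{m}
    \leq\frac12(\log N)^{4(i+1)}\frac{\delta_i}{m}.
  \end{equation*}
  Inserting these two bounds in~\eqref{eq:recursion} completes the
  induction.
\end{proof}

\section{The variance in short intervals}
\label{sec:variance}

Proposition~\ref{prop:collisions} exceeds the bound for uniform random
points by a factor of about $(\log N)^{4(i+1)}$. We now show that the
first summand in~\eqref{eq:crt} more than compensates for this. For
$m\in\calM$ and $t\in\ZZ$, put
\begin{equation*}
  A_m(t)=\EE_a\,e\parens*{\frac{at}{m}},
\end{equation*}
where $a$ is distributed as in the definition of the random root.
Below, $\sum_c^*$ denotes a sum over the $\varphi(m)$ invertible
classes $c$ modulo $m$, and $\bar c$ is the inverse of $c$.

\begin{lemma}\label{lem:gain}
  For every integer $h$ with $0<\abs h\leq N^5$,
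  \begin{equation*}
    \EE_m\,\frac{1}{\varphi(m)}\sideset{}{^*}\sum_{c}\abs{A_m(h\bar c)}^2\leq\parens*{\frac23}^v.
  \end{equation*}
\end{lemma}

\begin{proof}
  For a prime $q\mid m$, let $b_q$ be an inverse of $m/q$ modulo $q$.
  The residues of $a$ modulo the different primes $q$ are independent,
  so the Chinese Remainder Theorem gives
  \begin{equation*}
    \abs{A_m(h\bar c)}^2
    =\prod_{q\mid m}\frac12\parens*{1+\cos\frac{2\pi(r_q-r_q')b_qh\bar c}{q}}.
  \end{equation*}
  When $c$ is a uniform invertible class modulo $m$, the residues of
  $\bar c$ modulo the primes $q\mid m$ are independent and uniform
  among the non-zero classes. If $q\nmid h$, the cosine has mean
  $-1/(q-1)$, so the factor at $q$ has mean at most $1/2$. If $q\mid h$,
  that factor equals $1$.

  The integer $h$ has at most $5\log N/\log Q\leq\log N$ prime factors
  exceeding $Q$. It is therefore divisible by at most a third of the
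  primes in each $\calQ_i$. The prime factors of $m$ are chosen
  independently, so the average in the statement is at most
  $(\frac13+\frac23\cdot\frac12)^v=(\frac23)^v$.
\end{proof}

Put $\delta=\delta_w$. It follows from~\eqref{eq:w} that
$\delta^{-1}\leq(2P)^{2w+2}\leq N^2$ and
$\delta\leq(2P)^{-w}<(2P)^4/N$. Thus
\begin{equation}\label{eq:delta}
  N^{-2}\leq\delta\leq L/N.
\end{equation}
With $(\nu,n)$ the random root, define
\begin{equation*}
  D(x)=\frac1\delta\,\PP\parens*{\frac\nu n\in[x,x+\delta)}\qquad(x\in\TT).
\end{equation*}

\begin{proposition}[Variance]\label{prop:variance}
  We have
  \begin{equation*}
    \int_\TT(D(x)-1)^2\,dx\leq2e^{-3y/50}.
  \end{equation*}
\end{proposition}

\begin{proof}
  Let $G(h)=\EE\,e(h\nu/n)$, and let
  $\sigma(h)=(\sin(\pi h\delta)/(\pi h\delta))^2$, with $\sigma(0)=1$.
  The function $D$ has mean $1$, and its $h$th Fourier coefficient has
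  squared modulus $\sigma(h)\abs{G(h)}^2$. By Parseval's identity,
  \begin{equation}\label{eq:parseval}
    \int_\TT(D(x)-1)^2\,dx=\sum_{h\neq0}\sigma(h)\abs{G(h)}^2.
  \end{equation}
  By~\eqref{eq:delta}, the terms with $\abs h>N^5$ contribute at most
  $2/(\pi^2\delta^2\lfloor N^5\rfloor)\leq1/N$.

  For the other terms, we use~\eqref{eq:crt} and sort $\ell$ by its
  class modulo $m$. This gives
  \begin{equation*}
    G(h)=\EE_m\sideset{}{^*}\sum_cA_m(h\bar c)\,T_{m,c}(h),
    \qquad\textrm{where}\qquad
    T_{m,c}(h)=\EE_\ell\,\one_{\ell\equiv c\,(\mathrm{mod}\,m)}\,e(h\xi_m(\ell)).
  \end{equation*}
  Apply the Cauchy--Schwarz inequality jointly in $m$ and $c$. For
  $0<\abs h\leq N^5$, Lemma~\ref{lem:gain} yields
  \begin{equation}\label{eq:split}
    \abs{G(h)}^2\leq\parens*{\frac23}^v\,
    \EE_m\,\varphi(m)\sideset{}{^*}\sum_c\abs{T_{m,c}(h)}^2.
  \end{equation}

  The right side is non-negative, so after multiplying by $\sigma(h)$
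  we may sum it over all $h\in\ZZ$. We have the absolutely convergent
  expansion $\sum_h\sigma(h)e(hx)=\delta^{-1}K_\delta(x)$. Hence, for
  each fixed $m$, and with $\ell,\ell'$ independent and uniform in
  $\calL_{w+2}$,
  \begin{align*}
    \sum_{h\in\ZZ}\sigma(h)\sideset{}{^*}\sum_c\abs{T_{m,c}(h)}^2
    &=\frac1\delta\,\EE_{\ell,\ell'}\,\one_{\ell\equiv\ell'\,(\mathrm{mod}\,m)}\,
      K_\delta(\xi_m(\ell)-\xi_m(\ell'))\\
    &\leq\frac{C_w}{\delta}\leq\frac{(\log N)^{4(w+1)}}{m},
  \end{align*}
  by Proposition~\ref{prop:collisions}. Combining this
  with~\eqref{eq:parseval} and~\eqref{eq:split}, we obtain
  \begin{equation*}
    \int_\TT(D(x)-1)^2\,dx\leq\parens*{\frac23}^v(\log N)^{4(w+1)}+\frac1N.
  \end{equation*}
  Since $v\geq y/4-1$ and $\log(3/2)>2/5$, we have
  $(2/3)^v\leq\frac32e^{-y/10}$. By~\eqref{eq:loss} we have
  $(\log N)^{4(w+1)}\leq e^{y/25}$. Also $1/N\leq e^{-y}$. The integral
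  is thus at most $\frac32e^{-3y/50}+e^{-y}\leq2e^{-3y/50}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}
\label{sec:main}

It remains to pass from arcs of length $\delta$ to arcs of length
$\Delta$, and from probabilities to numbers of roots.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Let $J=\lfloor\Delta/\delta\rfloor$. By~\eqref{eq:delta} we have
  $J\geq1$, and so $\Delta/2\leq J\delta\leq\Delta$. Put
  \begin{equation*}
    D_J(x)=\frac1J\sum_{j=0}^{J-1}D(x+j\delta)
    =\frac{1}{J\delta}\,\PP\parens*{\frac\nu n\in[x,x+J\delta)}.
  \end{equation*}
  The triangle inequality gives $\norm{D_J-1}_2\leq\norm{D-1}_2$. By
  Proposition~\ref{prop:variance} and Chebyshev's inequality,
  \begin{equation*}
    \lambda\parens[\big]{\set{x\in\TT : D_J(x)<1/2}}\leq8e^{-3y/50}\leq e^{-y/20}
    =\exp\parens*{-\frac{\log L}{100\log\log N}}.
  \end{equation*}

  For every other $x$, the random fraction $\nu/n$ lies in
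  $[x,x+\Delta)$ with probability at least $J\delta/2\geq\Delta/4$. By
  Lemma~\ref{lem:support}, the number of distinct roots contributing to
  this event is at least
  \begin{equation*}
    \frac{\Delta}{4}\cdot\frac{N}{P^4}\geq\frac{\Delta N}{L},
  \end{equation*}
  and all of their moduli are squarefree $L$-smooth integers in
  $(N/L,N]$.
\end{proof}

\section{Proof of Proposition~\ref{prop:sharp}}
\label{sec:sharp}

We finish by counting the roots with smooth moduli, using Rankin's
method.

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
  The set in question grows with $L$, so we may take
  $L=\exp(\frac12\sqrt{\log N})$. Put $\theta=1/\log L$. Then
  $N^{-\theta}=L^{-4}$, and $p^\theta\leq e$ for all $p\leq L$. We may
  assume that $N$ is large, so that $\theta<1$.

  The function $R$ is multiplicative, and $R(p)\leq d$ for every prime
  $p$ because $f$ is primitive. Each $n\leq N$ satisfies
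  $(N/n)^{1-\theta}\geq1$. So the number of roots with $n\leq N$
  squarefree and $L$-smooth is at most
  \begin{equation*}
    N^{1-\theta}\prod_{p\leq L}\parens*{1+\frac{R(p)}{p^{1-\theta}}}
    \leq\frac{N}{L^4}\prod_{p\leq L}\parens*{1+\frac{3d}{p}}
    \ll\frac{N(\log L)^{3d}}{L^4},
  \end{equation*}
  by Mertens' Theorem. Each root lies in $[x,x+L/N)$ for a set of $x$
  of measure $L/N$. The total measure is therefore
  $\ll L^{-3}(\log L)^{3d}\ll L^{-2}=\exp(-\sqrt{\log N})$.
\end{proof}

\end{document}
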